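\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ve}{\varepsilon}
\def\PSL{{\rm PSL}}
\def\PGL{{\rm PGL}}
\def\PGaL{{\rm P\Gamma L}}
\def\Nm{{\rm Nm}\,}

\begin{document}
\title{Davenport's problem on value sets of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer Davenport's question on rational polynomials that take the same values modulo almost all primes, with no restriction on the number of composition factors. We show that two such polynomials $f,g$ always satisfy $g(x)=f(\lambda x+\mu)$. Either $\lambda$ and $\mu$ can be chosen rational, or the degree is divisible by $8$ and $\lambda$ is a rational multiple of $\sqrt2$. The second case occurs for every polynomial having a Dickson polynomial of degree $8$ as a right factor.
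\end{abstract}

\section{Introduction}

Two non-constant polynomials $f,g\in\Q[x]$ are called \emph{Kronecker conjugate} if $f(\F_\ell)=g(\F_\ell)$ for all but finitely many primes $\ell$. They are \emph{linearly related} over a field $k$ if $g(x)=f(\lambda x+\mu)$ for some $\lambda,\mu\in k$. Polynomials that are linearly related over $\Q$ are Kronecker conjugate, and in the 1960s Davenport asked how far the converse holds. The pair $x^8$, $16x^8$ shows that it does not always hold.

Fried \cite{Fried73} translated the question into group theory and proved the converse for indecomposable $f$. Polynomials with two indecomposable factors were treated by M\"uller and V\"olklein \cite{MV} and by M\"uller \cite{Mu98}. Since that work it has been conjectured that Kronecker conjugate polynomials over $\Q$ are always linearly related over $\C$; see the survey \cite{Fried12}. To our knowledge this has remained open for general $f$. Recently Behajaina, K\"onig and Neftin \cite{BKN} determined when $f(x)-g(y)$ is reducible. Reducibility is necessary for Kronecker conjugacy, but it is automatic when $f$ and $g$ have a common left factor, and this is the difficult case of Davenport's problem.

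The problem is closely tied to bicirculants. Inertia at $t=\infty$ acts on the roots of $(f-t)(g-t)$ with two cycles of equal length, so each factor of $f(x)-g(y)$ defines a bipartite bicirculant. Jin \cite{Jin}, building on \cite{DGJ}, classified the $2$-arc-transitive bicirculants by passing to normal quotients and then deciding which cyclic and metacyclic covers exist. In this paper we apply a loosely analogous reduction to the roots of $f-t$ and $g-t$, and obtain the following theorem.

\begin{theo}\label{main}
Let $f,g\in\Q[x]$ be Kronecker conjugate. Then one of the following holds:
\begin{itemize}
\item[(1)] $f$ and $g$ are linearly related over $\Q$;
\item[(2)] $8$ divides $\deg f$, and $f=F(l_1^2)$, $g=F(2l_2^2)$ for some $F\in\Q[x]$ and some linear $l_1,l_2\in\Q[x]$.
\end{itemize}
In particular, $f$ and $g$ are linearly related over $\Q(\sqrt2)$.
\end{theo}

The classical examples in (2) are $h(x^8)$ and $h(16x^8)$. They are the case $\alpha=0$ of a larger family, which we have not seen recorded. Define the Dickson polynomial $D_8$ by $D_8(w+\alpha/w,\alpha)=w^8+\alpha^8/w^8$.

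\begin{prop}\label{example}
For $\alpha\in\Q$ and non-constant $h\in\Q[x]$, the polynomials $h(D_8(x,\alpha))$ and $h(D_8(\sqrt2x,\alpha))$ are Kronecker conjugate, and are not linearly related over $\Q$.
\end{prop}

We do not decide whether every pair in case (2) is of this form.

The paper is arranged in the following way. Section 2 contains the notation and some lemmas on covers of the line. In Section 3 we reduce to two minimal covers of a common normal quotient, and settle the non-affine ones. Dihedral and cyclic covers of odd degree are treated in Section 4, and double covers in Section 5. The results above are proved in Section 6. The use of complex conjugation at infinity goes back to Fried \cite{Fried73}, and kernels of block systems are studied in a similar spirit in \cite{KN,BKN}. The classification of finite simple groups enters through Theorem \ref{list}.

\section{Preliminaries}

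In this section we fix Kronecker conjugate polynomials $f,g$, set up the language used throughout, and prove several lemmas. After scaling both polynomials, $f$ is monic of degree $n$.

\subsection{Levels}
Let $X$ and $Y$ be the sets of roots of $f-t$ and $g-t$. Let $A$ and $G$ be the groups induced on $X\cup Y$ by the absolute Galois groups of $\Q(t)$ and $\overline\Q(t)$. By Fried's criterion \cite{Fried73,Mu98}, Kronecker conjugacy is equivalent to the condition
\begin{equation}\label{K}
\text{an element of $A$ fixes a point of $X$ if and only if it fixes a point of $Y$.}\tag{K}
\end{equation}
A generator $\sigma$ of inertia at $\infty$ is a full cycle on both $X$ and $Y$, so (K) gives $\deg g=n$. Write the roots as Laurent series in $t^{-1/n}$, let $x_0\in X$ have rational coefficients, and identify $x_0^{\sigma^i}$ with $i\in\Z_n$. Complex conjugation of coefficients gives an element $\iota\in A$ which inverts $\sigma$ and acts on $X$ as $i\mapsto-i$.

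A \emph{level} is a $G$-invariant partition $Z$ of $X$. If $|Z|=d$, its parts are the orbits of $\sigma_Z:=\sigma^d$. Thus $Z$ is $A$-invariant, and it may be identified with the set of roots of $h-t$ for a decomposition $f=h\circ f_1$ in $\Q[x]$; see \cite{FM}. We write $Z=\Z_d$ and denote its point $0$ by $z$. The kernel of $G$ on $Z$ is denoted by $K_Z$. The \emph{antipode} of $w\in Z$ is $\bar w=w+d/2$ if $d$ is even, and $\bar w=w$ otherwise. So $\iota$ fixes exactly $z$ and $\bar z$. For even $d$, the following are equivalent: $G_z$ fixes $\bar z$; the set $\{z,\bar z\}$ is a block; $h$ is \emph{even} after a translation.

Blocks of $Z$ containing $z$ are subgroups of $\Z_d$. For such a block $B$ we always use the following notation:
\[
m=|B|,\qquad U=Z/B,\qquad h=h'\circ q\ \text{ with }\deg q=m,\qquad u=q(z).
\]
The block is \emph{minimal} if $m>1$ and $q$ is indecomposable.

\begin{lemma}\label{basic}
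\begin{itemize}
\item[(1)] $A$ is faithful on $X$ and on $Y$.
\item[(2)] Each level of $X$ has a counterpart in $Y$ with the same size and kernel, and the corresponding left factors of $f$ and $g$ are Kronecker conjugate.
\item[(3)] $f$ is a polynomial in the $e$-th power of a linear polynomial if and only if $g$ is.
\end{itemize}
\end{lemma}
\begin{proof}
Parts (1) and (2) are known \cite{Fried73,Mu98}. If $N\unlhd A$, then $\gamma$ fixes an $N$-orbit if and only if some element of $\gamma N$ fixes a point. So the sets of $N$-orbits on $X$ and $Y$ satisfy (K), and hence have equal size. Take for $N$ the kernel on $X$, on $Y$, or on a level. For (3), the centralizer of $G$ in either symmetric group lies in $\langle\sigma\rangle$, so both deck transformation groups equal the centre of $G$.
\end{proof}

\subsection{Indecomposable factors}

\begin{theo}[{M\"uller \cite{Mu95}}]\label{list}
The geometric monodromy group of an indecomposable $q\in\Q[x]$ of degree $m$ is one of the following:
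\begin{itemize}
\item[(1)] cyclic or dihedral of prime degree;
\item[(2)] $S_m$ with $m\geq4$, or $A_m$ with $m\geq5$ odd;
\item[(3)] $\PGaL_2(8)$ with $m=9$;
\item[(4)] $\PGL_2(5)$ or $\PGaL_2(9)$, where up to linear changes $q$ is $x^4(x^2+6x+25)$ or $(x^2-405)^4(x^2+50x+945)$, respectively.
\end{itemize}
\end{theo}

We call $q$ \emph{affine} in case (1). Otherwise let $T$ be the socle of the group, or $A_4$ if $m=4$. Then $T$ is $2$-transitive. Hence in any coset of $T$ in its normalizer the number of fixed points has mean $1$ and mean square $2$, and so \emph{every such coset contains a derangement}. By Ritt's second theorem \cite{Ritt}, of two indecomposable right factors of different degrees at least one is affine.

We call a polynomial \emph{dihedral} if it has exactly two finite critical values and its finite ramification indices are at most $2$. It is then a Chebyshev polynomial up to linear changes, so it has right factors of all degrees dividing its own. In odd degree it is determined by its critical values up to a linear substitution. Note also that real polynomials of odd degree that are linearly related over $\C$ are linearly related over $\R$.

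For a minimal block $B$, we define a normal subgroup $N_B$ of $A$ with $K_Z\leq N_B\leq K_U$. If $q$ has soluble monodromy, then $m$ is a power of a prime $\ell$, and we put $N_B/K_Z=O_\ell(K_U/K_Z)$. Otherwise we put $N_B/K_Z=(K_U/K_Z)\cap T^{U}$. Since $\sigma_U\in K_U$, the group $N_B$ is transitive on $B$. In the insoluble case $N_B/K_Z$ is a direct product of diagonal copies of $T$ by Scott's lemma \cite{Scott}. In that case also $\sigma_U^2\in N_B$; for $m=9$ this holds because $\iota$ inverts $\sigma_U$.

\begin{lemma}\label{indep}
Let $B$ be minimal with $q$ non-affine.
\begin{itemize}
\item[(1)] If $q$ is insoluble, two blocks moved by the same diagonal factor are isomorphic $K_U$-sets. If such a pair exists, then $Z$ has a non-trivial block of size prime to $m$.
\item[(2)] If $m$ is even and $\bar u\neq u$, then $K_U$ induces a group containing $T\times T$ on the union of the blocks $B$ and $\bar B$ over $u$ and $\bar u$.
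\end{itemize}
\end{lemma}
\begin{proof}
Automorphisms of $T$ preserve the class of point stabilizers, except for $A_6$ of degree $6$. The exception does not arise, since $\sigma_U$ is a $6$-cycle on both blocks. The points with a given stabilizer in $K_U$ form a block which meets $B$ at most once. This proves (1).

For (2), note that $\iota$ fixes two points of $B$ and none of $\bar B$. So these blocks are not isomorphic $K_U$-sets, which settles the insoluble case. If $m=4$ and (2) fails, then by Goursat's lemma the two $S_3$-quotients of $K_U$ coincide. Then $\iota$ has the same parity on $B$ and $\bar B$, which is false.
\end{proof}

\subsection{Classes}
A \emph{class} on $Z$ is a homomorphism $\psi$ from $G_z$ to a finite group. It defines a Galois cover of the $z$-line, and we speak of its branch points. It is unramified at $\infty$ exactly when it is trivial on $\sigma_Z$. We say that $\psi$ is \emph{inner} if it is trivial on $K_Z$. It \emph{descends} along $B$ if it extends to a class on $U$. This happens whenever $\psi$ is trivial on $N_z$ for some $N\unlhd G$ which lies in $K_U$ and is transitive on $B$, since then $G_u=NG_z$. In that case we take the extension which is trivial on $N$.

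Classes with values in $\F_p$ are written additively, and $[\phi]$ is the Kummer class of a rational function $\phi$. If $\phi$ is real, then $\iota$ inverts $[\phi]$. We write $\psi_w$ for the conjugate of $\psi$ on $G_w$. The relation ``$\psi_w=\psi_{w'}$ on $K_Z$'' is $G$-invariant, and $\psi$ is \emph{constant on $B$} if this relation holds for all $w,w'\in B$. The norm $\Nm\psi$ is a class on $U$. It equals $\sum_{w\in B}\psi_w$ on elements fixing $B$ pointwise, and $\Nm[z-a]=[u-q(a)]$.

A \emph{two-point class} is an $\F_2$-class with exactly two branch points, both finite. The \emph{class of} a dihedral polynomial is the two-point class which distinguishes rotations from reflections. It is branched at the two critical values.

\begin{lemma}\label{descent}
Let $B$ be minimal and let $\psi$ be an $\F_p$-class on $Z$. Then $\psi$ descends along $B$ in each of the following cases:
\begin{itemize}
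\item[(1)] $p=2$, $m$ is odd, and $\psi$ is constant on $B$;
\item[(2)] $p$ is odd, $m\neq p$, $\iota$ inverts $\psi$, and either $\psi$ is inner, or $m$ is odd and $\psi$ is constant on $B$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose first that $\psi$ is inner. The group $(N_B)_z/K_Z$ is a $p'$-group or has the form $T_z\times T^j$. It has no quotient of order $p$, unless $p$ is odd and $T$ is $A_5$ or $\PSL_2(8)$. In these two cases $\iota$ acts on $B$ as an element of $T_z$, so it centralizes $T_z/T_z'$, while it inverts $\psi$. Thus $\psi$ is always trivial on $(N_B)_z$, and it descends.

If $\psi$ is constant on $B$ and $p\nmid m$, apply this to the inner class $m\psi-\Nm\psi$. In the remaining case $T$ is $A_m$ with $m\geq9$, or $T=\PSL_2(8)$ with $p=3$. Consider the action of $G_u$ on $B\times\F_p$ defined by $\psi$. Here $K_Z$ acts centrally. So the last term $N$ of the derived series of $K_U$ induces a perfect central extension of $T$ by a $p$-group. The Schur multiplier of $T$ is prime to $p$, so this extension is $T$. Since $T_z$ has no quotient of order $p$, the class $\psi$ is trivial on $N_z$.
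\end{proof}

\begin{lemma}\label{RH}
Let $\psi$ be an $\F_p$-class with exactly two branch points, both finite. Suppose that it descends to $\varphi$ along a block of size $m>1$. Then one of the following holds.
\begin{itemize}
\item[(1)] $\varphi$ is ramified at $\infty$, and $p\mid m$. The branch points of $\psi$ lie in one fibre of $q$, whose other points have index divisible by $p$.
\item[(2)] $p=2$ and $\varphi$ is a two-point class. The polynomial $q$ has no finite critical values besides the branch points of $\varphi$. In these two fibres the branch points of $\psi$ have index $1$ and the other points have index $2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\varphi$ have $k$ finite branch points. In their fibres, all points except the branch points of $\psi$ have index divisible by $p$. The finite ramification of $q$ totals $m-1$, so $(km-2)(1-1/p)\leq m-1$. Hence either $k=1$, or $k=p=2$ and equality holds.
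\end{proof}

In case (2) we say that $q$ \emph{matches} $\psi$. Then $q$ is quadratic or dihedral. If moreover $\psi$ is the class of a dihedral polynomial $r$, then $q\circ r$ is dihedral.

\begin{lemma}\label{spor}
Let $B$ be minimal of even size $m\geq6$, and let $\theta$ be an inner two-point class with real branch points. Then $q$ has monodromy group $S_m$, and $\theta$ is trivial on $(N_B)_z$.
\end{lemma}
\begin{proof}
The claim is clear for $S_m$, so we exclude case (4) of Theorem \ref{list}. Neither of those polynomials has a fibre with exactly two points of odd index, both real. (The first is non-negative on $\R$, and its other critical value is $-50000/27$.) By Lemma \ref{RH}, $\theta$ does not descend, so it restricts to the quadratic character of $T_z$.

The induced monomial representation of $T=\PSL_2(m-1)$ has two constituents of degree $m/2$, which are interchanged by $\sigma_U\in\PGL_2(m-1)\setminus T$. The difference $S$ of their projections is a real symmetric matrix, and by $2$-transitivity its off-diagonal entries are non-zero. As $\theta$ is unramified at $\infty$, we may let $\sigma_U$ act as a cyclic shift. Then $S_{i+1,j+1}=-S_{i,j}$. Since $m/2$ is odd, $S_{m/2,0}=-S_{0,m/2}$, a contradiction.
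\end{proof}

Let $\theta$ be an $\F_2$-class on $Z$ which is unramified at $\infty$. The representation of $G$ induced from $(-1)^\theta$ has a basis indexed by $Z$, which $G$ permutes up to sign and $\sigma$ permutes cyclically. The \emph{sign vector} $\ve(\gamma)\in\{\pm1\}^Z$ is the image of the all-ones vector under $\gamma$. Then $\ve(\sigma)=1$, and
\begin{equation}\label{cocycle}
\ve_{w^\delta}(\gamma\delta)=\ve_w(\gamma)\,\ve_{w^\delta}(\delta).
\end{equation}
It follows that equality of the functions $\ve_w$ on $G$ is a $G$-invariant relation on $Z$. The part containing $z$ is the largest block along which $\theta$ descends to a class unramified at $\infty$. If $\theta$ is the class of a dihedral factor, then $\gamma^{-1}\sigma_Z\gamma$ acts on the fibre of this factor over $w$ as $\sigma_Z^{\ve_w(\gamma)}$.

\section{Reduction}

In this section we set up the induction. Assume that $n>1$ and that Theorem \ref{main} holds in smaller degrees. Our aim is to prove that $f$ and $g$ are linearly related over $\R$.

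Choose an indecomposable right factor $f_1$ of $f$ according to the first of the following cases that is possible:
\begin{itemize}
\item[(I)] $f_1$ is affine of odd degree;
\item[(II)] $f_1$ is non-affine;
\item[(III)] $f_1$ is quadratic.
\end{itemize}
By Lemma \ref{basic} and induction,
\[
f=h\circ f_1,\qquad g=h\circ g_1,
\]
where $h,f_1\in\Q[x]$ and $g_1\in\Q(\sqrt2)[x]$ is an indecomposable rational polynomial followed by a real linear one. Let $Z$ be the level of $h$, let $d=|Z|$, and let $X_w$ and $Y_w$ be the fibres over $w\in Z$. A factor of prime degree is affine if and only if the corresponding kernel is soluble. So $g$ falls under the same case as $f$. In case (I), $f_1$ is cyclic if and only if $g_1$ is, by Lemma \ref{basic}(3).

\begin{prop}\label{nonaffine}
In case {\rm(II)}, $f$ and $g$ are linearly related over $\R$.
\end{prop}
\begin{proof}
Let $H$ be the stabilizer of $x_0$ in $G\langle\iota\rangle$. It suffices to show that $H$ fixes a point of $Y$. Put $K=K_Z$ and $H_0=H\cap K$. Then $H_0$ is normal in $H$ and maximal in $K$. Let $L$ be the group induced by $K$ on $Y_z\cup Y_{\bar z}$. By Lemma \ref{indep}, applied to $Y$, either $Y_z$ and $Y_{\bar z}$ are isomorphic $K$-sets, or $L\geq T\times T$. In the first case the isomorphism is unique, so it commutes with $\iota$.

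Suppose that $H_0$ induces all of $L$. Then $\iota H_0$ contains a derangement of $Y_z\cup Y_{\bar z}$. This element fixes only $z$ and $\bar z$ in $Z$, so it fixes no point of $Y$. It fixes $x_0$, contrary to (K).

By maximality of $H_0$, the action of $K$ on $X_z$ therefore factors through $L$. Two commuting copies of $T$ cannot both act non-trivially on $X_z$, so this action factors through the action on $Y_w$ for some $w\in\{z,\bar z\}$. By Theorem \ref{list} these two actions have the same kernel. They are equivalent, because $\sigma_Z$ is a full cycle in both. Hence $H_0$ fixes exactly one point $y$ of $Y_w$. If we can take $w=z$, then $H$ fixes $y$.

Otherwise the points of $Y$ fixed by $H_0$ form a block which misses $Y_z$. Its size is prime to $\deg g_1$. Its size is also odd, since otherwise it would contain the antipode of $y$, which would then lie in $Y_z$. If this block were non-trivial, Ritt's theorem would put $g$ in case (I). So the block is $\{y\}$, and $H$ fixes $y$.
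\end{proof}

\section{Dihedral and Cyclic Covers}

This section deals with case (I). Let $p=\deg f_1$, and let $V$ be the Sylow $p$-subgroup of $K_Z$. An element $v\in V$ acts on $X_w$ as $\sigma_Z^{\lambda_w(v)}$ and on $Y_w$ as $\sigma_Z^{\lambda'_w(v)}$, where $\lambda_w(v),\lambda'_w(v)\in\F_p$.

Some root $y_0\in Y_z$ has its coefficients in a field $\Q(\sqrt2,\rho^{1/p})$, where $\rho\in\Q(\sqrt2)$ and the root is real. The largest subfield of this field that is abelian over $\Q$ is $\Q(\sqrt2)$. Identify $Y$ with $\Z_n$ by means of $y_0$. Then for every integer $j\equiv\pm1\pmod 8$ prime to $n$, some element $\gamma_j\in A$ acts on $X$, $Y$ and $Z$ as multiplication by $j$.

Let $P$ be the Sylow $p$-subgroup of $Z=\Z_d$, of order $p^r$, and let $P_s\leq P$ have order $p^s$. Take $j\equiv-1$ modulo the $p'$-part of $8n$, and $j\equiv1+kp^s\pmod{p^{r+1}}$, where $1\leq s\leq r$ and $k\in\F_p^*$. The fixed set of $\gamma_j$ in $Z$ is $P_s\cup\bar P_s$. On the fibres over $w=id/p^s$ and over $\bar w$, it acts as a translation by $J(w)=J(\bar w)=ki$. Applying (K) to the elements of $\gamma_jv\langle\sigma_Z\rangle$ gives, for every $v\in V$,
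\begin{equation}\label{values}
J+\lambda(v)\ \text{ and }\ J+\lambda'(v)\ \text{ have the same set of values on }P_s\cup\bar P_s.
\end{equation}
Taking $j\equiv1\pmod{p^{r+1}}$ instead, we see that the same holds on $P\cup\bar P$ with $J=0$.

Call $v$ \emph{even} or \emph{odd} if $\lambda_{\bar w}(v)=\lambda_w(v)$ or $\lambda_{\bar w}(v)=-\lambda_w(v)$, respectively, for all $w$. For even $d$ this means that $\sigma^{n/2}$ centralizes or inverts $v$, so $\lambda'$ gives the same notions.

\begin{lemma}\label{even}
We have $\lambda_w+\lambda_{\bar w}=\lambda'_w+\lambda'_{\bar w}$ on $V$ for all $w\in Z$.
\end{lemma}
\begin{proof}
We must show that $\lambda'(v)=\lambda(v)$ for even $v$. Suppose not. Since $P$ is a $p$-group, a suitable combination of translates is an even $v$ for which $\lambda'(v)-\lambda(v)$ is a non-zero constant on $P$. By \eqref{values}, each function $J+\lambda(v)$ is then surjective on its domain $P_s$. Likewise $\lambda(v)$ is surjective on $P$. The same holds for all $P$-translates of $v$.

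Let $s\geq1$ be least such that $\lambda(v)$ is non-constant on some coset of $P_s$ in $P$. After translating $v$, this coset is $P_s$. Then $\lambda(v)$ is a non-constant function on $P_s/P_{s-1}=\F_p$. We can choose $k\neq0$ so that $J+\lambda(v)$ is not injective on $\F_p$, and hence not surjective. This is a contradiction.
\end{proof}

\begin{prop}\label{dihedral}
If $f_1$ and $g_1$ are dihedral, then $f$ and $g$ are linearly related over $\R$.
\end{prop}
\begin{proof}
Let $\theta,\theta'$ be the classes of $f_1,g_1$, with sign vectors $\ve,\ve'$. If $\theta=\theta'$, then $f_1$ and $g_1$ have the same critical values, and we are done. So assume that $\theta\neq\theta'$. Applying Lemma \ref{even} to the conjugates of $\sigma_Z$ gives
\[
\{\ve_w(\gamma),\ve_{\bar w}(\gamma)\}=\{\ve'_w(\gamma),\ve'_{\bar w}(\gamma)\}\qquad(w\in Z,\ \gamma\in G).
\]
So $d$ is even, and the functions $\eta_w=\ve_w\ve'_w$ satisfy $\eta_w=\eta_{\bar w}$.

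We claim that $\ve_z=\ve'_{\bar z}$. Let $E$ be the block $\{w:\eta_w=\eta_z\}$, and let $G^\pm=\{\gamma:\eta_z(\gamma)=\pm1\}$. On $G^-$ the displayed equality gives $\ve_z=\ve'_{\bar z}=-\ve_{\bar z}$. Define relations on $E$ by $w\sim_\pm w'$ if $\ve_w\ve_{w'}$ is constant on $G^\pm$. By \eqref{cocycle}, both relations are invariant under translation by $E$, and an element of $G_z\cap G^-$ maps one to the other. Their parts are thus cosets of subgroups of equal order in a cyclic group, so the relations coincide. As $z\sim_-\bar z$, we get $z\sim_+\bar z$. Since $1\in G^+$, it follows that $\ve_z=\ve_{\bar z}=\ve'_{\bar z}$ on $G^+$. The claim follows.

Let $B=\{w:\ve_w=\ve_z\}$. Since $\theta\neq\theta'$, we have $\bar z\notin B$, so $m$ is odd. By the claim, $B$ is also the corresponding block for $\ve'$, and the antipodal map on $U$ commutes with $G$. So we may take $h'$ to be even, and $\theta,\theta'$ descend to classes on $U$ which are interchanged by $u\mapsto-u$. By Lemma \ref{RH}, $q\circ f_1$ and $-q\circ g_1$ are dihedral of the same odd degree, with the same critical values. Hence they are linearly related over $\R$, and so are $f$ and $g$.
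\end{proof}

The cyclic case needs three lemmas. They hold on an arbitrary level $Z$.

\begin{lemma}\label{notp}
Let $a\neq b$ be real, and suppose that the $\F_p$-class $c=[(z-b)/(z-a)]$ satisfies $c_z+c_{\bar z}=0$ on $K_Z$. Then $c$ is not constant on a minimal block of size $m\neq p$.
\end{lemma}
\begin{proof}
Suppose that it is. If $m$ is even, then $\bar z\in B$, so $c$ is inner. By Lemmas \ref{descent} and \ref{RH}, $c$ descends to a class $\varphi$ with $\varphi(\sigma_U)\neq0$, and $p\mid m$. So $q$ is insoluble. Put $u^*=q(\bar z)$. The homomorphism $\varphi_u+\varphi_{u^*}$ on $K_U$ is trivial on $K_Z$, and takes the value $2\varphi(\sigma_U)\neq0$ on $\sigma_U$. But $\sigma_U^2\in N_B$ and $N_B/K_Z$ is perfect, a contradiction.
\end{proof}

\begin{lemma}\label{sum}
Let $\theta$ be a two-point class with real branch points. Then there are $\gamma_1,\ldots,\gamma_k\in G$, with $k$ a power of $2$, such that $\sum_i\ve(\gamma_i)=0$.
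\end{lemma}
\begin{proof}
By Lemma \ref{RH} we may pass to a coarser level, and assume that $\theta$ does not descend to a class unramified at $\infty$. If $\theta$ is not inner, then $K_Z$ acts on the induced module as a diagonal $2$-group with no fixed vector, and we sum over this group.

So let $\theta$ be inner. Then $|Z|>1$, and by Lemmas \ref{descent} and \ref{RH} there is no minimal block of odd size. Let $B$ be a minimal block. If $N_B$ has a non-zero fixed vector, then $\theta$ is trivial on $(N_B)_z$. It therefore descends to a class ramified at $\infty$, and $\sigma_U$ acts as $-1$ on the fixed space of $N_B$.

If $m\leq4$, we sum over the $2$-group $N_B/K_Z$. The sum is fixed by both $N_B$ and $\sigma_U$, so it is zero. If $m\geq6$, then $N_B/K_Z=A_m^{U}$ by Lemmas \ref{spor} and \ref{indep}. After alternate basis vectors in each block are negated, $N_B$ acts by permutations, and $\ve(1)$ has alternating signs on each block. Some $\gamma\in N_B$ interchanges the two halves of every block. Then $\ve(1)+\ve(\gamma)=0$.
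\end{proof}

\begin{lemma}\label{notinner}
If $a,b\in\Q(\sqrt2)$ are distinct, then the $\F_p$-class $c=[(z-b)/(z-a)]$ is not inner.
\end{lemma}
\begin{proof}
Suppose that $c$ is inner. Then $|Z|>1$, and by Lemma \ref{notp} the only minimal block $B$ has size $p$. We work modulo $K_Z$, so that $N_B$ is abelian. Let $\Lambda$ be the group induced by $G_u$ on $B\times\F_p$ by means of $c$. Elements of $\Lambda$ that are trivial on $B$ are functions on $B=\F_p$, and $\sigma_U$ shifts them. For such a function $\kappa$, the commutator $[\kappa,\sigma_U]$ lies in the image of $N_B$, so it commutes with $\sigma_U$. Thus $\kappa$ is an affine function.

Consider inertia at $q(a)$. If $q(a)$ is not a critical value, we obtain a non-zero affine function supported on at most two points. So $p=3$ and $q(a)=q(b)$. This excludes cyclic $q$, since for such $q$ the real numbers $q(a)$ and $q(b)$ are distinct, and one of them is not critical. If $q$ is dihedral and $q(a)$ is critical, the square of an inertia generator is a non-zero even affine function, hence a constant. Then the whole fibre lies in $\{a,b\}$. So in all cases $p=3$, $q$ is dihedral and $q(a)=q(b)$.

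After real linear changes, $q=z^3-3z$ and $a^2\in\Q(\sqrt2)$. Let $\theta$ be the class of $q$, which is branched at $\pm2$, and put $u_0=q(a)$.

Suppose first that $u_0=\pm2$. Then $c$ descends to $\varphi=\pm[u-u_0]$. This class takes the same non-zero value on all conjugates of $\sigma_U$. Choose $\gamma_1,\ldots,\gamma_k$ for $\theta$ by Lemma \ref{sum}. The product of the elements $\gamma_i^{-1}\sigma_U\gamma_i$ is trivial on $Z$, but its value under $\varphi$ is $k\varphi(\sigma_U)\neq0$. This is a contradiction.

Hence $u_0\neq\pm2$. Now $\Lambda$ contains all affine functions, and $|\Lambda|=54$. The image of $N_B$ is generated by $\sigma_U$ and the constants, and the quotient of $\Lambda$ by it is $S_3$. This gives a surjective class $\varphi\colon G_u\to S_3$ with sign $\theta$. It has inertia of order $2$ at $\pm2$ and of order $3$ at $u_0$, and no other branch point. Since $K_U/N_B$ is a $2$-group and $S_3$ has no non-trivial normal $2$-subgroup, $\varphi$ is inner on $U$. So $|U|>1$. Let $B'$ be a minimal block of $U$, with factor $q'$ of degree $m'$.

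Let $m'$ be even. Then $\varphi$ is trivial on $(N_{B'})_u$, because $(N_{B'})_u/K_U$ is a $2$-group or has no quotient $\Z_3$ or $S_3$. So $\varphi$ descends. If $m'=2$, then $q'$ matches $\theta$. Thus $q'\circ q$ is dihedral and $Z$ has a block of size $2$, which is false. If $m'\geq4$, the fibre of $q'$ through $u_0$ has ramification at least $2(m'-1)/3$. The fibre through $\pm2$ is a different one, and has ramification at least $(m'-2)/2$. Hence $m'=4$, and $q'=3x^4-4x^3$ up to real linear changes. The points $\pm2$ then correspond to the roots of $3x^2+2x+1$, which are not real.

So $m'$ is odd. By Lemmas \ref{descent} and \ref{RH}, $q'$ matches $\theta$, and $q'\circ q$ is dihedral. Since $B$ is the only minimal block of $Z$, we have $m'=3$. Consider the action on nine points defined by $\varphi$ and $B'$. If $q'(u_0)$ is not a critical value, inertia there is a single $3$-cycle $\kappa$. Then $[\kappa,\sigma_{U/B'}]$ moves exactly two of the three triples, so it does not commute with $\sigma_{U/B'}$. This is impossible, as $N_{B'}/K_U$ is abelian. Therefore $q'(u_0)$ is critical, which means that $u_0=\pm1$. But then $a$ has degree $3$ over $\Q$, contrary to $a^2\in\Q(\sqrt2)$.
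\end{proof}

We return to the level $Z$ of Section 3.

\begin{prop}\label{cyclic}
If $f_1$ and $g_1$ are cyclic of odd degree, then $f$ and $g$ are linearly related over $\R$.
\end{prop}
\begin{proof}
Let $a,b\in\Q(\sqrt2)$ be the critical values of $f_1,g_1$. We are done if $a=b$, so assume that $a\neq b$. Here $V=K_Z$, and on this group $\lambda'_w-\lambda_w=c_w$, where $c=[(z-b)/(z-a)]$ is suitably normalized. Lemma \ref{even} gives $c_z+c_{\bar z}=0$ on $V$. By Lemma \ref{notinner}, $c$ is not inner, so $d$ is even.

Suppose that $h$ is even, say $h=h'(z^2)$. Then $\Nm c=[(u-b^2)/(u-a^2)]$ is trivial on $K_Z$, and hence on $K_U$, as $K_U/K_Z$ is a $2$-group. Lemma \ref{notinner} gives $b=-a$. So $f_1$ and $-g_1$ are linearly related over $\R$, and we are done.

We show that $h$ must be even. Otherwise the block $C=\{w:c_w=c_z\text{ on }V\}$ is non-trivial, for if it were trivial then $G_z$ would fix $\bar z$. By Lemma \ref{notp}, the only minimal block in $C$ is $B=P_1$.

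Let $q$ be cyclic. Then $q(a)\neq q(b)$, so Lemma \ref{notinner} gives $\gamma\in K_U$ with $\Nm c(\gamma)\neq0$. After multiplying by a power of $\sigma_U$, we may assume that $\gamma$ fixes $B$ pointwise. The function $w\mapsto c_w(\gamma)$ on $B$ has non-zero sum, so it is not affine. Hence $w\mapsto c_w([\gamma,\sigma_U])$ is not constant on $B$. But $[\gamma,\sigma_U]\in K_Z$, a contradiction.

So $q$ is dihedral; let $\ve$ be the sign vector of its class. Choose $\gamma\in G_u$ with $\ve_u(\gamma)=-1$, and put $v=[\sigma_U,\gamma^{-1}\sigma_U\gamma]\in V$. On the $p^2$ points of $X$ over $w\in U$, the two entries of this commutator lie in $\Z_p\wr\Z_p$. They have rotation parts $1$ and $\ve_w(\gamma)$. Both have coordinate sum $1$, since $\sigma_U^p$ is central. So on the block over $w$, the function $\lambda(v)$ is a polynomial whose coefficient of degree $p-2$ is a fixed non-zero multiple of $1-\ve_w(\gamma)$. The coefficients for $u$ and $\bar u$ have non-zero sum. Hence the even part of $v$ is non-constant on $B$. Taking differences of translates, we find an even element whose function on $B$ equals $J$. By Lemma \ref{even} we may cancel $J$ in \eqref{values}. Thus
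\begin{equation}\label{noJ}
\lambda(v)\ \text{and}\ \lambda'(v)\ \text{have the same set of values on }B\cup\bar B,\ \text{for all }v\in V.
\end{equation}

Choose an odd $v$ with $c_z(v)=e\neq0$. Take a suitable average of $v$ under a multiplier of order $p-1$ which is trivial on the $p'$-part. We may then assume that $\lambda(v)$ is $\alpha$ at $z$ and $\alpha+\beta$ on the rest of $B$.

Suppose that some odd $v'$ with $c_z(v')=0$ has $\lambda(v')\neq0$ on $B$. Taking differences, we may make $\lambda(v')$ a non-zero constant on $B$, and so we can give $\alpha$ any value. By \eqref{noJ}, $\alpha\in\{0,-\beta\}$ if and only if $\alpha+e\in\{0,-\beta\}$. This is impossible for odd $p$.

So there is no such $v'$. Then $\beta=0$, and \eqref{noJ} gives $\alpha+e=-\alpha$. Hence $\lambda'_z=-\lambda_z$ on odd elements, that is, $\lambda_z=\lambda'_{\bar z}$ on $V$. The block $\{w:\lambda_w=\lambda_z\}$ is now contained in $C$. It does not contain $B$, so it is trivial, and the same holds for $\lambda'$. Therefore $G_z$ fixes $\bar z$, and $h$ is even.
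\end{proof}

\section{Double Covers}

This section deals with case (III), in which $f$ and $g$ have no right factor of odd degree greater than $1$. After real linear changes,
\[
f=h(x^2+a),\qquad g=h(\pm x^2+b).
\]
For $\gamma\in G\langle\iota\rangle$ fixing $w\in Z$, let $\lambda_w(\gamma)\in\F_2$ be $0$ or $1$ according as $\gamma$ fixes or swaps the two points of $X_w$. Define $\lambda'_w$ from $Y_w$ in the same way. On $G_z$ these are the classes $[z-a]$ and $[z-b]$. Applying (K) to $\gamma$ and $\gamma\sigma_Z$ gives
\begin{equation}\label{signs}
\{\lambda_w(\gamma):w^\gamma=w\}=\{\lambda'_w(\gamma):w^\gamma=w\}.
\end{equation}

Let $M\leq G_z\cap G_{\bar z}$ be a subgroup such that every element of $\iota M$ fixes exactly the two points $z\neq\bar z$ of $Z$. Put $\nu=\lambda_z+\lambda_{\bar z}$ and $\nu'=\lambda'_z+\lambda'_{\bar z}$. By \eqref{signs}, on $\iota M$ we have $\nu=\nu'$ and $(\lambda_z+\lambda'_z)(\lambda_z+\lambda'_{\bar z})=0$. The two factors are affine functions with sum $\nu'$. Therefore
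\begin{equation}\label{tri}
\nu\text{ and }\nu'\text{ vanish on }M,\quad\text{or}\quad\lambda_z=\lambda'_z\text{ on }\iota M,\quad\text{or}\quad\lambda_z=\lambda'_{\bar z}\text{ on }\iota M.
\end{equation}

The first lemma holds on any level $Z$ which is refined by a quadratic factor of $f$. We write $\chi_w$ for the action on the two points of that factor over $w$.

\begin{lemma}\label{good}
Let $B$ be minimal of even size $m\geq4$, and let $e\in\F_2$. Call $\gamma\in\iota G$ \emph{good} if it fixes $z$, and either fixes no other point of $Z$, or fixes exactly one other point $w$ and satisfies $\chi_z(\gamma)+\chi_w(\gamma)=e$. Then some good element fixes only $z$. Moreover, for each two-point class $\theta$ with real branch points there are good $\gamma_1,\gamma_2$ with $\theta(\gamma_1^{-1}\gamma_2)=1$.
\end{lemma}
\begin{proof}
Let $N$ be generated by the elements of odd order in $K_U$, and let $N_0$ be the kernel of $K_U$ on $B\cup\bar B$. By Lemma \ref{indep}, $N$ induces $T\times T$ on $B\cup\bar B$, or $T$ if $\bar B=B$. Elements of $\iota K_U$ fix only $u$ and $\bar u$ in $U$. So in each of the cosets $\iota N$ and $\iota\sigma_UN$ we can prescribe the action on $B$ within its coset of $T$, with no fixed points outside $B$.

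For $S_m$ with $m\geq6$, both cosets contain an element fixing only $z$. For $S_4$ the second coset does. In case (4) of Theorem \ref{list} the first coset does, since $\iota$ acts on $B$ as an element of $T$. This proves the first claim. It also proves the second if $\theta$ is non-trivial on $N_0$.

So let $\theta$ be trivial on $N_0$. Then $\theta$ is inner, and $q$ has monodromy group $S_m$ by Lemma \ref{spor}. Thus $\theta$ is trivial on $N_z$, and by Lemma \ref{RH} it descends to a class which is non-trivial on $\sigma_U$. It now suffices to find a good element in each of the two cosets. Only $\iota N$ with $m=4$ remains. This coset contains an element fixing exactly two points $z,w$, so we need only show that $\chi_z\neq\chi_w$ on $N_0$.

Suppose otherwise. Let $\Lambda$ be the group induced by the stabilizer of $u$ in $G\langle\iota\rangle$ on the eight points over $B$. Let $\Lambda_0$ be its kernel on $B$, and let $\Lambda_1$ be the image of $\langle\sigma_Z\rangle$, of order $2$. Since $N$ is $2$-transitive on $B$, the group $N_0$ maps into $\Lambda_1$. As $A_4$ has no quotient of order $2$, the image $\bar N$ of $N$ satisfies $\bar N\cap\Lambda_0\leq\Lambda_1$. So $\bar N$ centralizes $\Lambda_0/\Lambda_1$, which forces $\Lambda_0=\Lambda_1$.

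Hence $|\Lambda|=48$, and the dihedral group $\langle\sigma_U,\iota\rangle$ is a Sylow $2$-subgroup of $\Lambda$. So $\bar N$ is not ${\rm SL}_2(3)$, and $\bar N\cong A_4$. Then $\chi$ is trivial on $N_z$ and descends along a block of even size. This is impossible, because $\chi$ is ramified at $\infty$.
\end{proof}

Now suppose that $h$ is even. Choose a longest chain of levels $Z=Z_0,Z_1,\ldots,Z_r=S$ joined by quadratic factors, and let $z=z_0,z_1,\ldots,z_r=s$ be their base points. After translations,
\[
z_i=q_i(z_{i-1})=e_iz_{i-1}^2+c_i\qquad(1\leq i\leq r).
\]
Write $h=h_0(s)$; then $h_0$ is not even. Let $\chi$ be the class $[s-c_r]$ on $S$. For $1\leq j<r$ let $\xi_j=[z_j+c_j]$, which describes the action on the two points over $-z_j$. For $0\leq i<r$ put
\[
M_i=\{\gamma\in K_S\cap G_{z_i}:\ \chi_{\bar s}(\gamma)=0\text{ and }\xi_j(\gamma)=0\text{ for }i<j<r\}.
\]
Like $\iota$ itself, every element of $\iota M_i$ fixes exactly the points $\pm z_i$ of $Z_i$.

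\begin{lemma}\label{tower}
\begin{itemize}
\item[(1)] An $\F_2$-class on $Z_i$ that vanishes on $M_i$ is a sum of some of the $\xi_j$ with $j>i$ and a class that descends to $S$.
\item[(2)] Let $1\leq i\leq r$ and $a'\neq c_i$, and suppose that $\theta=[(z_i-c_i)(z_i-a')]$ vanishes on $M_{i-1}$. If $i<r$, then $a'=-c_i$. If $i=r$ and $S$ has no minimal block of even size, then a right factor of $h_0$ of odd degree greater than $1$ matches $\theta$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Put $L=K_S\cap G_{z_i}$, so that $K_S=L\langle\sigma_S\rangle$. After adding some of the $\xi_j$, the class restricts on $L$ to $0$ or to $\chi_{\bar s}$. In the first case it descends to $S$. So suppose that it restricts to $\chi_{\bar s}\neq0$.

This restriction is invariant under $G_{z_i}$, and $G_s=K_SG_{z_i}$. Hence $\chi_w=\chi_{\bar s}$ on $L$ for every $w$ in the $G_s$-orbit of $\bar s$. Both classes are $1$ on $\sigma_S$, so they agree on $K_S$. Let $C=\{w:\chi_w=\chi_s\text{ on }K_S\}$. Then $\bar s\notin C$, so $|C|$ is odd, and $G_s$ fixes the block $\bar s+C$. Write $h_0=h_1\circ R$, where $R$ belongs to $C$. Then we may take $h_1$ to be even, and $C$ is non-trivial since $h_0$ is not even. Summing over $C$ and over $\bar s+C$ gives
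\begin{equation}\label{normchi}
\chi_s=[R(s)-R(c_r)],\qquad\chi_{\bar s}=[R(s)+R(c_r)]\qquad\text{on }K_S.
\end{equation}
Adding the class $[R(s)+R(c_r)]$ now returns us to the first case.

(2) Let $i<r$. By (1), the sum of $\theta$ and some of the classes $[z_i-c_i]$, $[z_i+c_i]$ descends along $q_{i+1}$. Its finite branch points are therefore non-zero and symmetric about $0$. This forces $a'=-c_i$.

Let $i=r$. Since $\theta(\sigma_S)=0$, the restriction of $\theta$ to $K_S$ is $0$ or $\chi_s+\chi_{\bar s}$. In the first case $\theta$ is inner, so $|S|>1$, and $\theta$ descends along a minimal block of odd size by Lemma \ref{descent}. Otherwise \eqref{normchi} holds, and $\theta+[R(s)^2-R(c_r)^2]$ is inner. Then $\theta$ descends along a minimal block contained in $C$. In both cases Lemma \ref{RH} finishes the proof.
\end{proof}

\begin{prop}\label{double}
In case {\rm(III)}, $f$ and $g$ are linearly related over $\R$.
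\end{prop}
\begin{proof}
We distinguish three cases according to the minimal blocks of $Z$.

\smallskip
\emph{Case 1: $Z$ has no minimal block of even size.} The class $[z-a]$ does not descend along a non-trivial block of odd size. Indeed, otherwise $q-q(a)$ would be $z-a$ times a square, and $f$ would have a right factor of odd degree. The same holds for $[z-b]$. By Lemma \ref{descent}, the $\lambda_w$ are pairwise distinct on $K_Z$, and so are the $\lambda'_w$.

If $d$ is odd, then \eqref{signs} gives $\lambda_z=\lambda'_z$ on $\iota K_Z$. If $d$ is even, apply \eqref{tri} with $M=K_Z$. Its first alternative fails. So does the third, which would make $G_z$ fix $\bar z$. Thus $\lambda_z=\lambda'_z$ on $\iota K_Z$ in both cases, and $[(z-a)(z-b)]$ is inner.

If $a\neq b$, then $d>1$, and a factor of odd degree matches this class. Then $[z-a]$ descends along that factor, which is impossible. So $a=b$. Since $\lambda_z(\iota)=\lambda'_z(\iota)$, the sign in $g$ is $+$.

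\smallskip
\emph{Case 2: $Z$ has a minimal block of even size at least $4$.} Apply Lemma \ref{good} with $\chi=\lambda$ and $e=0$. By \eqref{signs}, $\lambda_z=\lambda'_z$ on all good elements. So $[(z-a)(z-b)]$ is not a two-point class, that is, $a=b$. Evaluating on one good element shows that the sign in $g$ is $+$.

\smallskip
\emph{Case 3: $h$ is even.} We use the notation of Lemma \ref{tower}. By Lemma \ref{basic}(3), $a=0$ if and only if $b=0$, and then $f=g$. So let $ab\neq0$. Put $a_1=q_1(a)$ and $b_1=q_1(b)$. The quartic $q_1\circ f_1$ is dihedral with critical values $c_1$ and $a_1$, and its class restricts to $\nu$ on $G_z$. The same holds for $g_1$, $b_1$ and $\nu'$.

We first show that $a=\pm b$. Suppose that $r=1$ and $S$ has a minimal block of even size. Apply Lemma \ref{good} to $S$ with $e=1$. After multiplication by $\sigma_S$ if necessary, a good element fixes exactly the points $\pm z$ of $Z$, so $\nu=\nu'$ on it. Hence $[(s-a_1)(s-b_1)]$ is not a two-point class, and $a_1=b_1$.

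In all other cases we apply \eqref{tri} with $M=M_0$. By Lemma \ref{tower}(1), a class vanishing on $M_0$ has its branch points symmetric about $0$. So the second and third alternatives give $a=\pm b$. Under the first alternative, Lemma \ref{tower}(2) gives $a_1=-c_1=b_1$ if $r\geq2$. If $r=1$, it gives a dihedral right factor of $f$ whose degree is not a power of $2$, which is excluded in case (III).

As $h$ is even, we may now assume that $b=a$. Suppose that $g=h(-x^2+a)$. Then $\lambda_z\neq\lambda'_z$ on every element of $\iota G_z$. Let $i\leq r$ be largest such that $D=q_i\circ\cdots\circ q_1\circ f_1$ is dihedral, and let $\theta$ be the class of $D$. Its branch points are real, and one of them is $c_i$.

We claim that some $\gamma\in\iota G$ fixes exactly the points $\pm z_{i-1}$ of $Z_{i-1}$ and has $\theta(\iota^{-1}\gamma)=1$. If $i=r$ and $S$ has a minimal block of even size, this follows from Lemma \ref{good}, as above. Otherwise it suffices to show that $\theta$ does not vanish on $M_{i-1}$. If it did, Lemma \ref{tower}(2) would show that either $q_{i+1}\circ D$ is dihedral, or $f$ has a right factor of odd degree. Both are impossible, so the claim holds.

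After multiplying $\gamma$ by a power of $\sigma_{Z_{i-1}}$, we may assume that it fixes $x_0$. Both $\iota$ and $\iota^{-1}\gamma$ act as reflections on the roots of $D-z_i$. So $\gamma$ acts there as a rotation with a fixed point, that is, trivially. All fixed points of $\gamma$ in $Z$ lie over $z_i$, so $\lambda_w(\gamma)=0$ for each of them. Now \eqref{signs} gives $\lambda'_z(\gamma)=0=\lambda_z(\gamma)$, a contradiction. Hence the sign in $g$ is $+$, and the proof is complete.
\end{proof}

\section{Proof of Main Theorem}

We can now put the cases together.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
We use induction on $n$; the case $n=1$ is trivial. By Propositions \ref{nonaffine}, \ref{dihedral}, \ref{cyclic} and \ref{double}, the polynomials $f$ and $g$ are linearly related over $\R$. After rational translations, neither has a term of degree $n-1$. Then $g(x)=f(\lambda x)$ with $\lambda$ real and $\lambda^n\in\Q$.

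Every automorphism of $\overline\Q$, acting on the coefficients of Laurent series, fixes $x_0$. By (K) it fixes a root of $g-t$. Comparing leading coefficients, it fixes a root of $x^n-\lambda^n$. So $\lambda^n$ is an $n$-th power in $\Q_\ell$ for almost all $\ell$. By the Grunwald--Wang theorem \cite[Chapter X]{AT}, there is $\rho\in\Q$ such that either $\lambda^n=\rho^n$, or $8\mid n$ and $\lambda^n=2^{n/2}\rho^n$.

In the first case $\lambda$ is rational, and (1) holds. In the second case $\lambda=\pm\sqrt2\rho$. Since $f(\lambda x)\in\Q[x]$, the polynomial $f$ is even, and (2) holds. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{example}.}
Both polynomials are rational, as $D_8$ is even. The ratio of their leading coefficients is $2^{4\deg h}$, which is not a rational $(8\deg h)$-th power. So they are not linearly related over $\Q$.

Let $\ell$ be a large prime. If $2$ is a square modulo $\ell$, the value sets clearly agree. Otherwise $\ell\equiv\pm3\pmod8$, and we must compare the values of $D_8(x,\alpha)$ on the solutions of $x^\ell=x$ and of $x^\ell=-x$. Write $x=w+\alpha/w$; if $\alpha=0$, take $w=x$ and set aside the common solution $x=0$. The first equation says that $w^{\ell-1}=1$ or $w^{\ell+1}=\alpha$. The second says that $w^{\ell-1}=-1$ or $w^{\ell+1}=-\alpha$.

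Neither $\ell-1$ nor $\ell+1$ is divisible by $8$. So there are eighth roots of unity $\omega_1,\omega_2$ with $\omega_1^{\ell-1}=\omega_2^{\ell+1}=-1$. Multiplying $w$ by the appropriate $\omega_i$ passes from one equation to the other and does not change $w^8$. Hence the two value sets of $D_8$ agree, and they still agree after $h$ is applied. \qed

\begin{thebibliography}{99}

\bibitem{AT} E. Artin and J. Tate, \emph{Class Field Theory}, Benjamin, New York, 1968.

\bibitem{BKN} A. Behajaina, J. K\"onig and D. Neftin, The Davenport--Lewis--Schinzel problem on the reducibility of $f(X)-g(Y)$, arXiv:2603.27728.

\bibitem{DGJ} A. Devillers, M. Giudici and W. Jin, Arc-transitive bicirculants, arXiv:1904.06467.

\bibitem{Fried73} M. Fried, The field of definition of function fields and a problem in the reducibility of polynomials in two variables, \emph{Illinois J. Math.} {\bf 17} (1973), 128--146.

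\bibitem{Fried12} M. Fried, Variables separated equations: strikingly different roles for the Branch Cycle Lemma and the Finite Simple Group Classification, \emph{Sci. China Math.} {\bf 55} (2012), 1--72.

\bibitem{FM} M. Fried and R. E. MacRae, On the invariance of chains of fields, \emph{Illinois J. Math.} {\bf 13} (1969), 165--171.

\bibitem{Jin} W. Jin, Two-arc-transitive bicirculants, arXiv preprint, November 2022.

\bibitem{KN} J. K\"onig and D. Neftin, Reducible fibers of polynomial maps, \emph{Int. Math. Res. Not.} (2024).

\bibitem{Mu95} P. M\"uller, Primitive monodromy groups of polynomials, \emph{Contemp. Math.} {\bf 186} (1995), 385--401.

\bibitem{Mu98} P. M\"uller, Kronecker conjugacy of polynomials, \emph{Trans. Amer. Math. Soc.} {\bf 350} (1998), 1823--1850.

\bibitem{MV} P. M\"uller and H. V\"olklein, On a question of Davenport, \emph{J. Number Theory} {\bf 58} (1996), 46--54.

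\bibitem{Ritt} J. F. Ritt, Prime and composite polynomials, \emph{Trans. Amer. Math. Soc.} {\bf 23} (1922), 51--66.

\bibitem{Scott} L. L. Scott, Representations in characteristic $p$, \emph{Proc. Sympos. Pure Math.} {\bf 37} (1980), 319--331.

\end{thebibliography}

\end{document}
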